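\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Bi-Lipschitz maps between contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $M'$ be closed contact manifolds of dimension $2n+1\geq5$. We prove that every diffeomorphism $M\to M'$, orientation preserving if $n$ is odd, is a uniform limit of homeomorphisms that are bi-Lipschitz for the Carnot-Carath\'eodory metrics.
\end{abstract}

\maketitle

\section{Introduction}

A contact structure $\xi$ with a scalar product determines a {\it Carnot-Carath\'eodory metric}, obtained by minimizing the length of curves tangent to $\xi$. All metric notions below refer to such metrics. On a closed manifold, the bi-Lipschitz class of the metric depends only on $\xi$. Gromov~\cite{G} proposed to find out how much of a distribution can be recovered from its metric. For contact manifolds, the basic question is what this bi-Lipschitz class remembers of $\xi$.

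Several results point towards rigidity. By Pansu's theorem~\cite{P}, Lipschitz maps satisfy the contact condition almost everywhere. Isometries, and even $1$-quasiconformal maps, are smooth contactomorphisms~\cite{CCLO}. For noncompact manifolds there are further obstructions at infinity~\cite{PT}. The contact condition also limits the extension of Lipschitz maps into the Heisenberg group $\H^n$, see~\cite{BF} and, for positive results,~\cite{WY}.

For maps between spaces of the same dimension $2n+1$, an obstruction was found by Balogh, Lang and Pansu~\cite{BLP}. If $n$ is odd, a contact structure determines an orientation, and they showed that Lipschitz maps have nonnegative local degree. They deduced that $(\H^n,\H^n)$ fails the Lipschitz extension property for odd $n$. It also follows that bi-Lipschitz homeomorphisms then preserve the orientation.

We show that, from dimension five on, this is the only obstruction to turning a diffeomorphism into a bi-Lipschitz map.

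\begin{theorem}\label{main}
Let $f\colon M\to M'$ be a diffeomorphism between contact manifolds of dimension $2n+1\geq5$, orientation preserving if $n$ is odd. Assume that $f$ is contact near a closed, possibly empty, set $Z$ with relatively compact complement. Then $f$ is a uniform limit of locally bi-Lipschitz homeomorphisms that agree with $f$ on $Z$.
\end{theorem}

\begin{corollary}\label{cor}
Let $n\geq2$.
\begin{enumerate}
\item Any two contact structures on a closed $(2n+1)$-manifold, inducing the same orientation if $n$ is odd, are bi-Lipschitz equivalent.
\item Let $A\subset\H^n$ be compact and let $f$ be a diffeomorphism of $\H^n$ that is contact near $A$. Then $f|_A$ extends to a bi-Lipschitz homeomorphism of $\H^n$.
\item A homeomorphism of $\H^n$ is a locally uniform limit of bi-Lipschitz homeomorphisms if and only if it preserves the orientation or $n$ is even.
\end{enumerate}
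\end{corollary}

Thus every overtwisted structure on $S^{2n+1}$ is bi-Lipschitz equivalent to the standard one. Neither tightness nor fillability is a bi-Lipschitz or quasiconformal invariant. Nor is the first Chern class, as the contact structures on $S^2\times S^3$ show.

The main step is to map a Darboux ball onto an overtwisted manifold. We remove a tube around a closed curve and glue it back by a contact map $\phi$ defined outside its core. This is modelled on the bypass attachments of Honda and Huang~\cite{HH}. We then isotope the tube into itself, so that it becomes much longer and thinner while its local geometry stays universally bounded. Iteration extends $\phi$ over the core as a bi-Lipschitz map. The thinning uses corrugations in the manner of Nash and Kuiper~\cite{N,K}, followed by a sweeping construction. The $h$-principle of Borman, Eliashberg and Murphy~\cite{BEM} then handles contact structures that are homotopic as almost contact structures. Finally, we push the homotopy obstructions to the boundary of an open set. The use of maps with bounded displacement in a hyperbolic-type metric goes back to Sullivan~\cite{S}.

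Section 2 collects background. In Section 3 we define the tube and the map $\phi$. Section 4 contains the thinning construction, and in Section 5 we extend $\phi$. Theorem~\ref{main} is proved in Section 6.

\section{The Heisenberg group and results from contact topology}

Throughout, $n\geq2$ and $m=n-1$. On $\H^n$ we use coordinates $(t,z,\zeta,q,p)\in\R^3\times\R^m\times\R^m$, the contact form
$$\theta=dt-\zeta\,dz+\tfrac12(q\,dp-p\,dq),$$
and the usual dilations $\delta_\eps$. A contact vector field $X_H$ is determined by its Hamiltonian $H=\theta(X_H)$. It is tangent to every Legendrian submanifold on which $H$ vanishes. The Legendrian planes
$$X_+=\{t=\zeta=0,\ p=0\},\qquad X_-=\{t=\zeta=0,\ q=0\}$$
meet along the $z$-axis, which we call the {\it axis}. Put $X=X_+\cup X_-$ and write its points as $y=(z,w)$, with $w=q$ or $w=p$.

A {\it profile} is a function $f$ on $X$, smooth on $X_\pm$, that is independent of $w$ near the axis. We extend it by $f(z,q,0)+f(z,0,p)-f(z,0,0)$ and denote the time-one map by $E_f$. Near $X_\pm$, under the identification $\H^n=J^1X_\pm$, the map $E_f$ adds the jet $j^1f$. Hence $E_fE_{f'}=E_{f+f'}$ near $X$ for $C^1$-small profiles.

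\begin{lemma}\label{identity}
Let $Z$ be a closed subset of a length space, and let $F$ be a locally $C$-Lipschitz self-map of its complement with $d(y,F(y))\leq C\,d(y,Z)$. Extended by the identity on $Z$, the map $F$ is $(2C+1)$-Lipschitz.
\end{lemma}

\begin{proof}
If $d(y,y')<\max\{d(y,Z),d(y',Z)\}$, almost shortest curves from $y$ to $y'$ avoid $Z$. Otherwise use the triangle inequality.
\end{proof}

Let $(P,\lambda)$ be the completed Liouville plumbing of two copies of $T^*S^m$. Its skeleton consists of two Lagrangian spheres $a,b$ meeting at one point. Near this point $\lambda=\frac12(q\,dp-p\,dq)$, $a=\{p=0\}$ and $b=\{q=0\}$. Let $\tau_a,\tau_b$ be the Dehn twists. We shall use the following results.

\begin{enumerate}
\item[(F1)] An almost contact structure that is contact near a closed set is homotopic, relative to this set, to a contact structure \cite[Theorem 1.1]{BEM}.
\item[(F2)] Let two contact structures be homotopic as almost contact structures, relative to a common overtwisted disc and to a closed set with connected complement. Then they are homotopic through contact structures relative to the same sets \cite[Theorem 1.2]{BEM}.
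\item[(F3)] Legendrian surgery along a Lagrangian sphere in a page amounts to cutting along the page and regluing by the Dehn twist. Contact $(+1)$-surgery corresponds to the inverse twist. These identifications are supported near the sphere \cite[Theorem 4.4]{vK}, \cite[Section 9]{A}.
\item[(F4)] The open book with page $P$ and monodromy $\tau_a\tau_b$ is the standard sphere $S^{2m+1}$. The Legendrian lifts of $a$ and $b$ are standard unknots. The lift of $\tau_b(a)$ is the cusp-sum of two unknots, so it is loose if $m\geq2$ and stabilized if $m=1$ \cite[Section 6]{CMP}, \cite[Section 2]{CM}.
\item[(F5)] In dimension at least five, contact $(+1)$-surgery along a loose Legendrian sphere yields an overtwisted manifold \cite[Theorem 1.1]{CMP}.
\end{enumerate}
A Legendrian is {\it loose} if in some chart it is the product of a stabilized arc in $\R^3$ with the zero section of $T^*Q$, for a closed manifold $Q$, see \cite[Section 2.1]{CMP}.

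\section{A partially defined contact map}

Let $\Gamma=P\times\R$ with the contact form $\gamma=d\rho+\lambda$. On $\Gamma\times\R^2$ consider the contact form $\gamma+z\,dx$. Each half $\{\pm z>0\}$ is the contactization of the symplectization of $\Gamma$, with Liouville form $\gamma/|z|$.

We enlarge these two symplectizations to the complete Weinstein cobordisms $W_\pm$ with positive end $\Gamma$ and one critical point of index $n$, whose belt sphere is $a$ for $W_+$ and $b$ for $W_-$. This adds the stable manifolds of the two critical points. The negative ends $\Gamma_a,\Gamma_b$ are the $(+1)$-surgeries of $\Gamma$ along $a$ and $b$. Put
$$D=W_-\cup\Gamma\cup W_+,\qquad T=D\times\R .$$
The translations $\tr_s$ in $x$ preserve the contact structure of $T$. We identify subsets of $D$ with the corresponding invariant subsets of $T$.

Let $A^0,B^0\subset D$ be the closures of the unstable manifolds of the two critical points. They are $n$-discs bounded by $a$ and $b$, and they are Legendrian at each level $x$. The {\it core} of $T$ is $K=(A^0\cup B^0)\times\R$.

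Let $\Sigma_t$ be the contact flow that multiplies $x$ by $e^t$ and acts on $W_\pm$ by the Liouville flow. It multiplies $z$ by $e^{-t}$. As $t\to\infty$, it pushes each compact subset of $D$ towards a compact subset of $\Gamma\cup A^0\cup B^0$.

\medskip
We now define $\phi$. Lift $\tau_a,\tau_b$ to strict contactomorphisms of $\Gamma$ that are trivial over the end of $P$. By (F3), there is a contactomorphism $\iota_a\colon\Gamma_a\to\Gamma$ which, outside a compact set, is the identity for $\rho\leq0$ and $\tau_a$ for $\rho\geq0$. Define $\iota_b$ in the same way. The maps
$$\phi_a=\iota_a^{-1}\tau_a\tau_b^{-1}\iota_a,\qquad \phi_b=\iota_b^{-1}\tau_a\tau_b^{-1}\iota_b$$
agree outside a compact set, since there both are equal to
\begin{equation}\label{ends}
\tau_a\tau_b^{-1}\quad\text{for }\rho\leq0,\qquad\qquad \tau_b^{-1}\tau_a\quad\text{for }\rho\geq0 .
\end{equation}
The manifolds $W_+\setminus A^0$ and $W_-\setminus B^0$ are the symplectizations of $\Gamma_a$ and $\Gamma_b$. The lifts of $\phi_a$ and $\phi_b$ therefore fit together to a contactomorphism
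$$\phi\colon T\setminus C\to T\setminus C',$$
where each of $C,C'$ is the union of $A^0\cup B^0$ with a compact domain in $\Gamma$. The map $\phi$ commutes with $\tr_s$ and $\Sigma_t$. If $U\subset D$ is a compact neighbourhood of $C$, then
$$U':=\phi(U\setminus C)\cup C'$$
is a compact neighbourhood of $C'$.

\begin{lemma}\label{contract}
There is a contact isotopy $\kappa_t$, $t\geq0$, of $T$ that commutes with translations and eventually keeps any compact subset of $D$ in any neighbourhood of $A^0\cup B^0$.
\end{lemma}

\begin{proof}
The Hamiltonian $\rho$ generates $Y=Z_\lambda+\rho\partial_\rho+z\partial_z$, where $Z_\lambda$ is the Liouville field of $P$. Cut it off by a function of $z$. Then add a compactly supported function on $W_\pm$ vanishing on $A^0\cup B^0$. This lets us prescribe $Y$ along the two discs. We arrange that $Yz=z$ on them, and that along them $Y$ is opposite to the Liouville field near the critical points.

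Let $V_t$ be the flow of $\dot\Sigma+2Y$, projected to $D$. Near $\Gamma$ its generator is $2Z_\lambda+2\rho\partial_\rho+z\partial_z$. Hence $a\cup b$ is a repeller, whose basin contains $\Gamma$ and both discs minus the critical points. At a critical point the generator is a Liouville field with negative eigenvalues along the disc. So the point is hyperbolic, and the open disc is its stable manifold. It follows that $A^0\cup B^0$ is a repeller whose basin contains $\Gamma$. Take $\kappa_t=V_{-t}\Sigma_t$ on $T$.
\end{proof}

\section{Thin embeddings of the tube}

All metrics on $\xi$ in this section have the form $d\alpha(\cdot,J\cdot)$, with $\alpha$ a contact form and $J$ a compatible complex structure. Such a metric on a subset of $T$ or of $\H^n$ is {\it $\Lambda$-tame} if its matrix $g$ in fixed invariant frames satisfies
$$|g|\,|g^{-1}|\leq\Lambda,\qquad |Dg|\leq\Lambda|g| .$$
This condition is unchanged if $g$ is multiplied by a constant. A map $e$ is {\it periodic} if $e\circ\tr_{\Pi'}=\tr_\Pi\circ\, e$, where $\Pi$ is the period given in the target and $\Pi'\geq1$. The aim of this section is the following result.

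\begin{proposition}\label{thin}
There exist an invariant neighbourhood $N$ of $K$ and a constant $\Lambda_0$ with the following property. Let $g$ be a $\Lambda$-tame metric of period $\Pi\geq1$ on an invariant neighbourhood $N_1$ of $K$. Then there is a periodic contact embedding $e\colon N\to N_1$ such that $e^*g$ is $\Lambda_0$-tame. Near $K$, it is isotopic through periodic contact embeddings to one of the maps $\Sigma_t$. The embedding and the isotopy are bounded in terms of $\Lambda$ and $N_1$.
\end{proposition}

Here ``bounded'' refers to derivatives, to those of the inverse maps, and to the size of the neighbourhoods on which the maps are embeddings. All constructions below are local in $x$, which gives these bounds. The point is that $\Lambda_0$ does not depend on $\Lambda$. We call a constant {\it universal} if it is independent of $g$, $\Lambda$ and $N_1$.

\subsection*{Tubes}
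A {\it shape} is a union $R=A\cup B$ of smooth closed $n$-discs $A\subset X_+$ and $B\subset X_-$. We require that their boundaries be transverse to the axis, and that they meet it in adjacent intervals, $B$ on the left. The common endpoint is the {\it junction}. A function $H$ {\it defines} $R$ if $H|_{X_+}$ is a defining function of $A$, positive inside, and $H|_{X_-}$ is a defining function of $B$, negative inside.

A {\it tube} is a periodic family of shapes $R_s$, $s\in\R$, with contact embeddings $c_s$ of their neighbourhoods into $T$, such that
\begin{itemize}
\item the {\it slices} $c_s(R_s)$ are pairwise disjoint;
\item the {\it generator} $H_s=\theta(c_s^{-1}\partial_sc_s)$ defines $R_s$.
\end{itemize}

Near $a\cap b$, the substitution $t=\rho+zx$, $\zeta=x$ turns $\gamma+z\,dx$ into $\theta$. It maps $A^0$ into $X_+\cap\{z\geq0\}$ and $B^0$ into $X_-\cap\{z\leq0\}$. By the Legendrian neighbourhood theorem, this chart extends to a chart $c$ taking a shape $R^*=A^*\cup B^*$, with $A^*$ and $B^*$ convex, onto the level $x=0$ of $K$. The {\it model tube} is $\tr_s\circ\, c$. Its generator $H^*$ equals $z$ near the junction. Conversely, a tube with shape $R^*$ and generator $H^*$ has the form $e\circ\tr_s\circ\, c$ for a contact embedding $e$ of a neighbourhood of $K$.

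A tube is {\it uniform} if the following conditions hold with universal constants.
\begin{enumerate}
\item The chart $c_s$ is defined on a neighbourhood of $R_s$ of definite radius, and $c_s^*g$ is tame there.
\item The generator and its derivatives in space and time are bounded. The transversality conditions in the definitions above hold uniformly.
\item For each $\eta>0$ there is $r>0$ such that the images of the $r$-neighbourhoods of $R_s$ and $R_{s'}$ are disjoint when $|s-s'|\geq\eta$.
\end{enumerate}
The shapes may be arbitrarily large. In (2) we only need derivatives up to some order fixed in advance.

\begin{lemma}\label{normal}
Let $c_s$ be a tube with generator $H_{0,s}$, and let $H_{\tau,s}$, $\tau\in[0,1]$, define shapes $R_{\tau,s}$. Then there is a family of contact germs $\psi_{\tau,s}$, starting from the identity, that preserve $X$ and take $R_{\tau,s}$ to $R_{0,s}$, such that $c_s\psi_{\tau,s}$ has generator $H_{\tau,s}$. If the tube is uniform and the family $H_{\tau,s}$ satisfies {\rm(2)}, also in $\tau$, then the new tubes are uniform.
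\end{lemma}

\begin{proof}
Along the shape, $X_H$ is not tangent to $X_\pm$, and on the axis it does not lie in $TX_++TX_-$. A partition of unity therefore gives a function $h$ vanishing on $X$ with $X_Hh>0$. Solve
$$(\partial_s-X_H)G+(\partial_tH)\,G=\partial_\tau H,\qquad G=0\ \text{ on }\{h=0\},$$
by integrating along short characteristics. The equation says that $\partial_s-X_H$ and $\partial_\tau-X_G$ commute. Let $\psi_{\tau,s}^{-1}$ be the flow of $-X_G$ in $\tau$. It transforms $H_{0,s}$ into $H_{\tau,s}$, and it preserves $X$ because $G|_X=0$. On $X$ it thus multiplies the generator by a positive function. So it follows the shapes and exists near them up to $\tau=1$. All estimates are local.
\end{proof}

The {\it moves} allowed on tubes are changes of the time $s$, and the following two.
\begin{itemize}
\item A deformation through tubes whose shapes stay in one of finitely many standard families. These families are introduced below, and each has a convex parameter set.
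\item The composition of the charts with contact germs taking one standard shape onto another. The germs must depend only on the parameters of the old shape.
\end{itemize}

Germs of the second kind will come from orientation preserving diffeomorphisms between the discs $A$, and between the discs $B$. If both are translations near the junction, their lifts to $J^1X_\pm$ glue. It is enough that they take the junction to within a bounded distance of the junction. Indeed, in our cases their restrictions to a bounded region around the junction factor through a compact contractible parameter set. The uniqueness of half-ball embeddings, with parameters, then gives a uniform correction in this region.

We now describe the main standard family. Fix a smooth convex function $\mu\geq0$ vanishing exactly on $(-\infty,1]$. Fix also a smooth increasing function $z^+\geq-\frac12$ that equals $z$ for $z\geq0$ and is constant for $z\leq-1$. For $1\leq k\leq n$, write the conditions
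$$z^+\geq w_1\geq\dots\geq w_{k-1}\geq0,\qquad w_k=\dots=w_m=0$$
as inequalities $l_i\leq0$, the first chain being omitted if $k=1$. Put $M_k=\sum_i\mu(l_i)$. This function is convex in $w$ and vanishes near the axis.

For $L_\pm\geq10$, let $u(z)$ have simple zeros $-L_-,0,L_+$ and a fixed form near each of them. We take $u$ concave on $[0,L_+]$, convex on $[-L_-,0]$, and $|u|=1$ at distance at least $1$ from the zeros. The profile
\begin{equation}\label{profile}
f=u(z)\mp M_k(\pm z,w)\qquad\text{on }X_\pm
\end{equation}
defines a shape $R_k(L_-,L_+)$. It consists of two convex bodies, which are $k$-simplices of sizes $L_\pm$, thickened by a bounded amount and joined near a vertex. We put $R_0=R_1(10,10)$.

\subsection*{A uniform tube with large slices}

\begin{lemma}\label{large}
The model tube can be changed by moves inside $N_1$ into a uniform tube of constant shape $R_n(L,L)$, for some $L$.
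\end{lemma}

\begin{proof}
Let $J$ be the complex structure of $g$. We may replace it by a universally comparable one. After mollification, all its derivatives are bounded in terms of $\Lambda$. Whenever we apply an ambient contact isotopy, we record it by pulling back $J$. Let $K_\pm$ be the two halves of $K$, slightly extended beyond their boundaries. They are foliated by the Legendrian leaves $x=\mathrm{const}$. We describe the construction on $K_+$; it is the same on $K_-$.

\smallskip
{\it Step 1: the junction line and the boundary.}
Hamiltonians of the form $\beta(x)\rho+Q_x(z,q,p)$, with $Q_x$ quadratic, fix the junction line pointwise. Their linearizations generate the stabilizer of $\partial_x$ in the conformal symplectic group of $\xi$. This stabilizer has a contractible subgroup acting simply transitively on compatible complex structures. After an isotopy, $J$ is therefore standard along the line, and we may take it standard near the line.

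Choose a contact form $\alpha$ that is standard near the line, put $u=\alpha(\partial_x)$, and measure leafwise gradients in $g_\alpha=d\alpha(\cdot,J\cdot)$. Multiplying $\alpha$ by a function multiplies $|\nabla u|^2$ along $u=0$ by the same function. So we can arrange $|\nabla u|=1$ there. Pick a thin collar of $u=0$, and alter $\alpha$ beyond it so that $|u|$ is nearly constant. After rescaling $\alpha$ and $x$ by constants, we have
$$\tfrac12\leq|\nabla u|\leq2\quad\text{on }\{|u|\leq4\},\qquad |u|\leq5\quad\text{on }K .$$
Moreover, $\alpha$ and $J$ are standard, and $u=z$, near the segment $I_0=\{|z|\leq3\}$ of the axis.

\smallskip
{\it Step 2: stretching the leaves.}
For large $L_1$ there are diffeomorphisms $\psi$ from the leaves to neighbourhoods of $L_1A^*$ with three properties. On $|u|\leq3$ they take $u$ to the signed distance from the boundary, and gradient lines to normals. They are the identity near $I_0$. They contract no vector by more than a universal factor.

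To construct $\psi$, first straighten the collar, which gives a map to some $L_0A^*$ with the first two properties. Then expand by a large factor $L_1/L_0$, keeping the distance to the boundary unchanged where it is at most $3$. Finally, undo this expansion near $I_0$ by precomposing with a map that is radial in $w$ and supported in a very thin cylinder. Each of these operations is the end of an evident isotopy.

Let $g_1$ be the pull-back of the Euclidean metric by $\psi$, and put
$$\mathbf q=\beta\,\bigl(g_1-\chi(u)\,du^2\bigr).$$
Here $\chi$ is a cut-off function equal to $1$ near $0$ and supported in $[-1,1]$. The cut-off $\beta$ vanishes near $I_0$ and equals $1$ wherever $\psi$ is not the identity. Then $\mathbf q\geq0$, its kernel contains $\nabla u$ along $u=0$, and $g_\alpha+\mathbf q$ is universally comparable to $g_1$. We claim that a $C^0$-small contact isotopy, with conformal factor close to $1$, changes the metric of the leaves to approximately $g_\alpha+\mathbf q$.

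Along $u=0$, the space $TK_+$ is coisotropic in $\xi$. It contains the complex line $E$ through $\nabla u$, which is orthogonal to the boundary of the leaf. Local first integrals of the line field $E\cap T\{u=0\}$, extended constantly along $\nabla u$, give $n-1$ functions that restrict to coordinates on this boundary. By a partition of unity, $\mathbf q$ is thus close to a finite sum of terms $\omega^2d\ell^2$ with $d\ell|_E=0$. It suffices to add one such term, assuming only that $d\ell|_E$ is small, by a map that almost preserves $E$ and its orthogonal complement.

Extend $\ell$ off $K_+$ so that its horizontal gradient is almost tangent to the leaves. Choose a leafwise field $v$ close to $\nabla\ell$ and tangent to $u=0$. Since $\iota_vd\alpha=(vu/u)\,\alpha$ on $TK_+$, there is a function $\pi$ vanishing on $K_+$ with $X_\pi=v$ along $K_+$. Up to small errors, $(d\ell,d\pi)$ is a similarity on the complex line through $\nabla\ell$ and vanishes on its orthogonal complement.

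On the cylinder $\R/\Z\times\R$, take a Hamiltonian $h_\tau(y;\cdot,\cdot)$ that moves the zero section to a sine curve traversed at the constant speed $(1+\omega^2|\nabla\ell|^2)^{1/2}(y)$. We let it vanish where $\omega(y)=0$. Consider the contact flow of
$$\nu^{-2}\,h_\tau(y;\nu\ell,\nu\pi)/d\ell(v).$$
It moves points by $O(1/\nu)$ and has conformal factor $1+O(1/\nu)$. In its variational equation, all terms are $O(1/\nu)$ except the second derivatives in the two fast variables. Up to $O(1/\nu)$, its differential on $\xi$ is therefore the identity on $\ker d\ell\cap\ker d\pi$, and that of the cylinder map on the span of $X_\ell$ and $X_\pi$. This adds approximately $\omega^2d\ell^2$ to the metric of the leaves and proves the claim.

Now extend $\psi^{-1}$, on the leaves $x=s$, to strict contact charts $c_s$ whose cotangent fibres are orthogonal to the leaves and which are standard near $I_0$. These choices form a contractible set. Along $X$, the metric $c_s^*g$ is conformal to the standard one up to a universal factor. The generator $H_s$ restricts to $u$ on $X$ and equals $z$ near $I_0$. Its other derivatives are not universally bounded. In the next step, $O(\cdot)$ may depend on them, while $\gtrsim$ is universal.

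\smallskip
{\it Step 3: passing to a small scale.}
Let $\mathsf S$ be the mollification at scale $\eps$ of $v\mapsto\lfloor v\rfloor+\frac12$. Put $S(v)=\mathsf S(v)-v$, and let $\tilde S$ be a periodic primitive of $S$. Let $0\leq\beta\leq0.49$ be supported in $(-3,3)$ and equal to $0.49$ on $[-2,2]$. With $v_\pm=u+\frac14\pm s/\eps$, and $\eps$ dividing the period, set
$$k_s=\eps\beta(u)\bigl(\tilde S(v_+)-\tilde S(v_-)\bigr),\qquad
\varphi_s=u+\partial_sk_s=u+\beta(u)\bigl(S(v_+)+S(v_-)\bigr).$$
For $|u|\geq1$, the function $\varphi$ has the sign of $u$ and $|\varphi|\geq\frac12$. For $|u|\leq2$,
$$\varphi=0.02\,u+0.49\,\bigl(\mathsf S(v_+)+\mathsf S(v_-)-\tfrac12\bigr).$$
If $|\varphi|\leq0.1$, one of the two staircases must be in the middle of a jump. So on $|u|\leq2$,
\begin{equation}\label{mono}
\partial_u\varphi\geq0.02,\qquad |\partial_u^2k|\leq\eps(1+\partial_u\varphi),\qquad |\varphi|\leq0.1\ \Longrightarrow\ \partial_u\varphi\gtrsim1/\eps .
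\end{equation}
Also $k$ and $\partial_uk$ are $O(\eps)$.

Consider the charts $c_sE_{k_s}\delta_\eps$ with the time $s/\eps^2$. Here $E_{k_s}$ is addition of the jet near each disc; the two definitions agree near $I_0$. For small $\eps$ these charts satisfy (1), since the Hessian of $k$ and its rescaled derivatives are universally bounded. Their generator is $\varphi\circ\delta_\eps+O(\eps)$, with derivatives. So (2) follows from \eqref{mono}.

To check (3), suppose that the slices at times $s<s'$ come close at scale $\eps$. Since $K_+\cup K_-$ is embedded, $s'-s=O(\eps)$. In the fixed chart $c_s$, the slice at a time $\sigma\in[s,s']$ is the graph of the jet of a function $h_\sigma$. The chart changes are $O(\eps)$-close to the identity. Hence, for a point $y_\sigma$ moving with speed $O(1)$,
$$\partial_\sigma h_\sigma(y)=\varphi_\sigma(y_\sigma)+O(\eps),\qquad
\partial_u\partial_\sigma h_\sigma(y)=(1+O(\eps))\,\partial_u\varphi_\sigma(y_\sigma).$$
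The second formula holds on $|u|\leq\frac32$, by the first two inequalities of \eqref{mono}.

If $|\varphi_\sigma(y_\sigma)|\geq0.1$ throughout, then $|h_{s'}-h_s|\gtrsim s'-s$. Otherwise \eqref{mono} gives
$$|d(h_{s'}-h_s)|\gtrsim\eps^{-1}\min\{s'-s,\eps^2\}.$$
After rescaling, this is (3). A disc of type $A$ can approach one of type $B$ only near $I_0$. There $h_\sigma$ depends only on $z$, so the same two estimates separate them.

Replacing $k$ by $\tau k$, $0\leq\tau\leq1$, preserves the signs and the monotonicity used above. This gives a deformation through tubes. By Lemma~\ref{normal} we can remove the errors $O(\eps)$ from the generators. The shapes are then dilates of the shapes parallel to $R^*$ at small distance, which form a standard family.

Put $L=L_1/\eps$. The final discs and those of $R_n(L,L)$ are uniformly smooth convex bodies, with inradius and diameter comparable to $L$. A rigid motion followed by a radial stretching identifies them uniformly and matches the junctions.
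\end{proof}

\subsection*{Sweeping}
We now make the slices small, one direction at a time. A slice is replaced by a window that runs back and forth across it.

\begin{lemma}\label{sweep}
Let $k\geq1$. A uniform tube of shape $R_k(L_-(s),L_+(s))$, where $L_\pm$ have universally bounded derivatives, can be changed by moves into a uniform tube of the same kind with shapes $R_{k-1}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{normal}, we may assume that the generator is the profile $f_s$ of \eqref{profile}. Fix $\eta>0$ so small that, for $0<s'-s\leq\eta$,
\begin{equation}\label{ambient}
c_s^{-1}c_{s'}=E_{\int_s^{s'}f}\qquad\text{and}\qquad \Bigl|j^1\!\int_s^{s'}f\Bigr|\gtrsim s'-s
\end{equation}
on a neighbourhood of $R_s$ of definite radius. We shall choose universal constants $r$, $Q$, $Q_1$, $\delta$ in this order, with $r,\delta$ small and $Q,Q_1$ large.

\smallskip
{\it The windows.}
Let $\sigma\in[-L_--1,L_++1]$, $W\geq1$ and $I=[\sigma-W,\sigma+W]$. Let $\pi$ be the nearest-point projection onto the $3$-neighbourhood of $I$, slightly smoothed. Denote the zeros of $u$ by $z_{-1}<z_0<z_1$, and put $z_i'=i+\pi(z_i-i)$. Thus $z_i'=z_i$ if $z_i$ is near $I$, and otherwise $z_i'$ lies on the same side of $I$ as $z_i$.

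Choose a function $v(z)$ with the simple zeros $z_i'$ and the same sequence of signs as $u$, such that
$$v=u\ \text{ on }I,\qquad \min\{u,0\}-r\leq v\leq\max\{u,0\}+r .$$
These conditions are convex, so $v$ can be chosen uniformly smooth in $z$ and in the parameters, with uniformly transverse zeros. We may take $v$ concave on $[z_0',z_1']$ if $z_0'\geq2$, and convex on $[z'_{-1},z_0']$ if $z_0'\leq-2$.

Let $\beta$ be a smooth step from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$. Define on $X_\pm$
$$f'=v(z)\mp M_k(\pm z,w)\mp\beta\bigl(\pm(z-\sigma)-W\bigr)\,\beta(\mp z/r)\,\mu(|w|^2/r^2).$$
This profile equals $f$ over $I$. It defines a shape $R'$ over $[z'_{-1},z'_1]$. Indeed, its zero set is uniformly regular, by convexity in $w$ where $v$ is not small and by the simplicity of the zeros elsewhere. The last term confines to a thin cylinder the part of $A'$ over $z\leq-r$ and the part of $B'$ over $z\geq r$. For small $r$, the window $R'$ therefore lies as close to $R_k$ as we wish. We fix $r$ so that \eqref{ambient} applies on the windows, and so that condition (3) separates them for $|s-s'|\geq\eta$.

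\smallskip
{\it The new tube.}
Put $\ell=L_-+L_+$. Let $\varsigma(s,\vartheta)$ be $1$-periodic in $\vartheta$ and run back and forth over $[-L_--1,L_++1]$ at constant speed, turning smoothly within a unit distance. With $\delta$ dividing the period, put $\sigma(s)=\varsigma(s,s/\delta)$, and let $f'_s$ be the corresponding window profile. Define the weight
$$\omega_s(z)=e^{-Q(z-\sigma(s))^2}\Big/\int_0^1e^{-Q(z-\varsigma(s,\vartheta))^2}\,d\vartheta .$$
Let $\beta_j(s)=\beta_0(s-j\delta)$ be a partition of unity at scale $\delta$, and set
$$\epsilon_j=\frac{\int\beta_j(\omega f'-f)\,ds}{\int\beta_j\,\omega\,ds},\qquad
\epsilon_s=\sum_j\beta_j(s)\,\epsilon_j,\qquad \varphi_s=\omega_s(f_s'-\epsilon_s).$$
The weight has mean $1+O(\delta)$ and is concentrated where $f'=f$. Hence $\epsilon_s$ is as small as we wish, with its spatial derivatives. By the choice of $\epsilon_j$, each term of
$$k_s=\sum_j\int_{-\infty}^s\beta_j\bigl(\omega(f'-\epsilon_j)-f\bigr)$$
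has compact support in $s$. So $k_s=O(\delta)$ with its spatial derivatives, and the charts $c_sE_{k_s}$ have generator $f_s+\partial_sk_s=\varphi_s$.

For $W=1$ we introduce the new time $\int\ell\,ds/\delta$. In this time the window moves with bounded speed. On the window, $\omega$ is comparable to $\ell$. Conditions (1) and (2) follow.

\smallskip
{\it Separation.}
Let $0<s'-s\leq\eta$. The two slices differ by the jet of $h=\int_s^{s'}\varphi$. We must bound $j^1h$ from below at points $y=(z,w)$ close to both windows. This also separates a disc of type $A$ from one of type $B$, since these can only come close near the axis, where $h$ depends only on $z$. If $s'-s\geq Q_1\delta$, then $h=\int_s^{s'}f+O(\delta)$ and \eqref{ambient} applies.

Let $s'-s\leq Q_1\delta$. Write $h=\Omega\bar f$, where $\Omega=\int_s^{s'}\omega$ and $\bar f$ is the mean of $f'-\epsilon$ for the probability measure $\omega/\Omega$ on $[s,s']$. Differentiating the weights gives
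\begin{equation}\label{cov}
d\bar f=\overline{d(f'-\epsilon)}+2Q\operatorname{Cov}(f'-\epsilon,\sigma)\,dz+O(\delta).
\end{equation}
Let $\sigma_*$ be the point of $\sigma([s,s'])$ nearest to $z$. There are two cases.

If $|z-\sigma_*|\leq\frac12$, then $|z-\sigma|<1$ outside a set whose measure is exponentially small in $Q$. There $f'=f$. Hence $\bar f$ is $C^1$-close to $f_s$ at $y$.

If $|z-\sigma_*|\geq\frac12$, then $\sigma$ has not turned on the side facing $z$, since $z$ lies between the turning points. So we may take $\sigma_*$ to be $\sigma(s)$ or $\sigma(s')$. Outside a set whose measure is exponentially small in $Q^{1/3}$, we have $|\sigma-\sigma_*|\leq Q^{-2/3}$. The covariance term in \eqref{cov} is then $O(Q^{-1/3})$. Hence $\bar f$ is $C^1$-close at $y$ to $f'_s$ or to $f'_{s'}$.

In both cases $|j^1\bar f(y)|\gtrsim1$, because $y$ is close to $R_s$ and to both windows. So the slices are disjoint for every $W$. For $W=1$, the function $d\log\Omega$ is bounded at $y$, and $\Omega\gtrsim\delta\min\{1,\Delta\}$, where $\Delta$ is the difference of the new times. This proves (3).

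\smallskip
{\it The deformation.}
Increase $W$ until $f'=f$, and then decrease $Q$ to $0$. During the second stage $\epsilon=O(\delta)$, so \eqref{cov} gives $\bar f=f_s+O(\delta)$ in $C^1$. At the end $k=0$. We have thus deformed the new tube into the old one through tubes. By Lemma~\ref{normal} we can remove $\epsilon$, so that all shapes lie in the standard family of windows.

\smallskip
{\it The new shapes.}
Let $W=1$ and $\sigma\geq10$. The disc $A'$ is convex and lies within a bounded distance of a $(k-1)$-simplex of size $\sigma$. A translation and a signed permutation of the coordinates bring it within a bounded Hausdorff distance of the disc $A$ of $R_{k-1}(10,\sigma)$. Two such uniformly smooth convex bodies are uniformly diffeomorphic: push both along their outer normals to a common surrounding parallel hypersurface. For $\sigma\leq10$, the discs $A'$ form a compact family up to translation, and we continue the identification by isotopy. The discs $B'$ are treated in the same way. The new sizes $L_\pm$ are smoothings of $\max\{10,\pm\sigma\}$. For $k=1$ we obtain the fixed shape $R_0$.
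\end{proof}

\begin{proof}[Proof of Proposition~\ref{thin}]
Apply Lemma~\ref{large} once and Lemma~\ref{sweep} $n$ times. We obtain a uniform tube $c_s$ of constant shape $R_0$.

For each standard family, choose contact germs from $R^*$ to its members, smoothly in the parameters. They exist because isotopies of shapes lift to contact isotopies. These germs turn all our tubes into tubes of shape $R^*$. A change of shape then alters the charts by a family of automorphisms of the germ at $R^*$. This family is parametrized by a convex set, so it is homotopic to a constant automorphism, which does not depend on $g$. Changes of time are homotopic to linear ones.

Hence there is a fixed germ $\psi\colon R^*\to R_0$ such that $c_s\psi$ is connected, through tubes of shape $R^*$, to $\tr_{e^ts}\circ\, c$ for some $t$. The latter tube is connected to $\Sigma_t\circ\tr_s\circ\, c$ through the tubes $\tr_{e^ts}\circ\,\Sigma_{\tau t}\circ c$. Apply Lemma~\ref{normal} along this path to the linear homotopies from the generators to $H^*$. We get a path of contact embeddings of a neighbourhood of $K$, from $\Sigma_t$ to an embedding $e$. As $c_s\psi$ is uniform, $e$ is an embedding on a universal neighbourhood $N$, and $e^*g$ is universally tame.
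\end{proof}

\section{A bi-Lipschitz extension of the partially defined map}

\begin{proposition}\label{extension}
There is a locally bi-Lipschitz homeomorphism $\Phi$ of $T/\Z$ that equals $\phi$ outside a compact set.
\end{proposition}

\begin{proof}
Fix a compact neighbourhood $U_0$ of $C$. By Lemma~\ref{contract}, there is a compact neighbourhood $U$ of the closure of $\bigcup_t\kappa_t(U_0)$. Let $\hat U$ be a compact connected neighbourhood of $U\cup U'$. Choose $t_0$ such that $\kappa_t(\hat U)\subset N$ for $t\geq t_0$. Choose $\Lambda$ such that $\kappa_{t_0}$ pulls back $\Lambda_0$-tame metrics to $\Lambda$-tame metrics on $\hat U$, and such that a fixed invariant metric $g_0$ is $\Lambda$-tame on $\hat U$.

Let $g$ be a periodic $\Lambda$-tame metric on $\hat U$. Proposition~\ref{thin}, precomposed with $\kappa_{t_0}$, gives a periodic embedding $e\colon\hat U\to U_0\cap U_0'$ such that $e^*g$ is again $\Lambda$-tame. This embedding is isotopic to some $\Sigma=\Sigma_t$ on all of $\hat U$. To see this, increase $t_0$, use the isotopy near $K$, and decrease $t_0$ to $0$. So $e$ extends to a periodic contactomorphism $\tilde e$ of $T$ that equals $\Sigma$ outside a compact subset of $D$. Since $\Sigma$ commutes with $\phi$, we have $\tilde e\phi\tilde e^{-1}=\phi$ outside a compact set $U_1\subset D$.

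Next we squeeze $U_1$ into $U$. Cut off $\kappa_t$ to an isotopy $\kappa_t'$ that is supported in the interior of $U$ and agrees with $\kappa_t$ on $U_0$. For large $t$, the map $\kappa=\kappa_t'^{-1}\kappa_t$ is the identity on $U_0$ and takes $U_1$ into the interior of $U$. Extend $\bar\kappa=\phi\kappa\phi^{-1}$ by the identity over $C'$. Then
$$\Psi=\bar\kappa\,\tilde e\,\phi\,\tilde e^{-1}\kappa^{-1}\colon\ U\setminus e(U)\to U'\setminus e(U')$$
is a contactomorphism. It equals $\phi$ near $\partial U$ and $e\phi e^{-1}$ near $e(\partial U)$. The derivatives and the displacement of $\Psi^{\pm1}$ are bounded independently of $g$.

Starting from $g_0$, we obtain inductively $e_k$ and $\Psi_k$. Put $j_k=e_1\cdots e_k$ and $j_0=\mathrm{id}$. All the metrics $j_k^*g_0$ are $\Lambda$-tame. Let $Z=\bigcap j_k(U)=\bigcap j_k(U')$. Define $\Phi$ to be $\phi$ outside $U$, the identity on $Z$, and
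$$\Phi=j_k\Psi_{k+1}j_k^{-1}\qquad\text{on }j_k(U)\setminus j_{k+1}(U).$$
This is a contactomorphism of the complement of $Z$, of period $1$.

Let $y$ lie in the $k$-th shell, and let $\varrho$ be the norm of the horizontal differential of $j_k$ at $j_k^{-1}(y)$. By tameness, $j_k$ multiplies all horizontal lengths by a factor comparable to $\varrho$ within a bounded distance of this point. So the horizontal differential of $\Phi$ at $y$ is bounded, and $d(y,\Phi(y))\lesssim\varrho$. Furthermore, a ball of definite radius about $j_k^{-1}(y)$ lies in $\hat U$ and misses $e_{k+1}(U_0)$. Hence $d(y,Z)\gtrsim\varrho$. By Lemma~\ref{identity}, $\Phi$ is locally Lipschitz. The same argument applies to $\Phi^{-1}$.
\end{proof}

\begin{proposition}\label{ot}
A Darboux ball admits a bi-Lipschitz homeomorphism onto an overtwisted contact manifold which is a contactomorphism outside a compact set.
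\end{proposition}

\begin{proof}
Let $\Gamma_0=P_0\times[-\rho_0,\rho_0]$ be a large compact part of $\Gamma$. Given a neighbourhood $O$ of $\Gamma_0\cup A^0\cup B^0$ and a large $t$, the map $\Sigma_t\Phi\Sigma_{-t}$ equals $\phi$ outside a compact subset of $O/e^t\Z$. So if $O/e^t\Z$ is embedded in a contact manifold, regluing by $\phi$ gives a bi-Lipschitz equivalent manifold.

Let $Y$ be the standard sphere, viewed as the open book with page $P$ and monodromy $\tau_b\tau_a$. Embed a neighbourhood of $\Gamma_0$ in its mapping torus, so that the Reeb flow from the top of $\Gamma_0$ around to its bottom is $\tau_b\tau_a$. Let $\mathcal L$ be the copy of $a$ in a page just below $\Gamma_0$. By (F4), $a$, $b$ and $\mathcal L$ are standard unknots. Removing a point of $\mathcal L$, we obtain $Y^\circ=J^1\R^m$, with $\mathcal L^\circ$ as the zero section.

The unknots $a$ and $b$ bound Lagrangian discs in the symplectization of $Y^\circ$. Use one of them in $z>0$ and the other in $z<0$. By the Lagrangian neighbourhood theorem, some $O$ embeds equivariantly in $Y^\circ\times T^*\R$, away from $\mathcal L^\circ\times\R$. Hence $O/e^t\Z$ embeds in $J^1(\R^m\times S^1)$, away from the zero section.

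Reglue by $\phi$. According to \eqref{ends}, this replaces $Y=\{z=0,\ x=0\}$ by the open book with monodromy
$$(\tau_a\tau_b^{-1})(\tau_b\tau_a)(\tau_b^{-1}\tau_a)^{-1}=\tau_a\tau_b,$$
and $\mathcal L$ becomes the lift of $\tau_a\tau_b^{-1}(a)$. Push it once around the open book. By the braid relation it becomes isotopic to the lift of
$$\tau_a\tau_b\tau_a\tau_b^{-1}(a)\simeq\tau_b\tau_a(a)=\tau_b(a).$$
By (F4), $\mathcal L$ is now loose or stabilized. Its product with the zero section of $T^*S^1$ therefore contains a loose chart, which we may take away from the removed point.

Since $n\geq2$, the manifold $\R^m\times S^1$ is an open subset of $S^n$. So any Legendrian sphere can be made loose by a bi-Lipschitz modification with compact support in its complement. Now perform Legendrian surgery on an unknot in the Darboux ball, and apply this modification to the belt sphere. Before the modification, $(+1)$-surgery on the belt sphere gives back the ball. After it, the result is overtwisted by (F5).
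\end{proof}

\begin{corollary}\label{formal}
Let $\xi_0,\xi_1$ be contact structures on an open ball, joined by a compactly supported homotopy of almost contact structures. Then there is a compactly supported homeomorphism of the ball that is locally bi-Lipschitz from $\xi_0$ to $\xi_1$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{ot} to both structures in the same Darboux ball, outside the support of the homotopy. By (F2) and Gray's theorem, the resulting structures differ by a compactly supported diffeomorphism.
\end{proof}

\section{Bi-Lipschitz approximation of diffeomorphisms}

It remains to remove the homotopy assumption. Let $(\Omega,\mathbf g)$ be a complete Riemannian manifold of bounded geometry. We call a contact structure, or a homotopy of almost contact structures, {\it bounded} if it is uniformly nondegenerate and has bounded covariant derivatives of each order.

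Let $\xi$ be a bounded contact structure and $Z\subset\Omega$ a closed set. Let $r\leq1$ be a regularization of $\min\{1,d(\cdot,Z)\}$, comparable to it and equal to $1$ outside a given uniform neighbourhood of $Z$. The {\it Whitney metric} on $\Omega\setminus Z$ is
$$r^{-2}\,\mathbf g|_\xi+r^{-4}\,\mathbf g|_{\xi^\perp}.$$
By dilating Darboux charts, one sees that it is complete, that it has bounded geometry, and that $\xi$ is bounded for it.

The bundle map that multiplies $\xi$ by $r$ and $\xi^\perp$ by $r^2$ is an isometry from $\mathbf g$ to the Whitney metric. It fixes the almost contact structure $\xi$. It takes bounded homotopies to bounded homotopies, since their coefficients in orthonormal frames are unchanged and the new frames are shorter.

\begin{proposition}\label{cover}
Let $\eta,\xi$ be bounded contact structures on $\Omega=Z_1\cup\dots\cup Z_k$, where the $Z_i$ are closed. Suppose that they are joined by a bounded homotopy on a uniform neighbourhood of each $Z_i$. Then there are bi-Lipschitz homeomorphisms $(\Omega,\eta)\to(\Omega,\xi)$ of arbitrarily small displacement.
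\end{proposition}

\begin{proof}
We use induction on $k$, the case $k=0$ being empty. We first reduce to the case where $\eta=\xi$ on a uniform neighbourhood of $Z_k$.

Cover $Z_k$ by balls $B_i$ of a small fixed radius, such that the balls $3B_i$ fall into finitely many disjoint families. We treat the families in turn. Let $\eta_t$ be the homotopy from $\eta$ to $\xi$, stationary on the region already treated. Let $\beta$ be a cut-off function supported in $3B_i$ and equal to $1$ near $2B_i$. By (F1), the almost contact structure $y\mapsto\eta_{\beta(y)}(y)$ is homotopic to a contact structure $\eta'$, relative to $2B_i$, to the treated region and to the end of $3B_i$. Corollary~\ref{formal} gives a bi-Lipschitz map from $\eta$ to $\eta'$ supported in $3B_i$. Undoing the last homotopy and then following $\eta_{\beta+t(1-\beta)}$ joins $\eta'$ to $\xi$, and this homotopy is stationary on the enlarged treated region.

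These choices can be made with uniform bounds. Indeed, in normal coordinates the data on the balls $3B_i$ form a precompact family in $C^\infty$. Consider a solution $\eta'$ for a limit datum $(\eta,\xi,\eta_t)$. For a nearby datum $(\tilde\eta,\tilde\xi,\tilde\eta_t)$, in terms of contact forms, take
$$\tilde\eta'=\eta'+\beta(\tilde\xi-\xi)+(1-\beta)(\tilde\eta-\eta).$$
Correct the bi-Lipschitz map by the small diffeomorphisms given by Gray's theorem, and perturb the homotopies accordingly. This solves the nearby problem, after an arbitrarily small shrinking of the treated region. Finitely many solutions therefore suffice.

The resulting structure is boundedly homotopic to $\eta$ on all of $\Omega$, so the assumptions on $Z_1,\dots,Z_{k-1}$ persist. Thus we may suppose that $\eta=\xi$ on a uniform neighbourhood of $Z_k$.

Give $\Omega\setminus Z_k$ the Whitney metric, with $r=1$ outside this neighbourhood. By the remarks above, the induction hypothesis applies. It gives a homeomorphism that is bi-Lipschitz and has small displacement for the Whitney metric. Such a map changes $r$ by a bounded factor. For $\mathbf g$ it is therefore locally bi-Lipschitz with a uniform constant, and it moves $y$ by at most a constant times $d(y,Z_k)$. By Lemma~\ref{identity}, its extension by the identity is bi-Lipschitz.
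\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\eta$ be the contact structure of $M$, and let $\xi$ be the pull-back by $f$ of that of $M'$. On a ball, two cooriented almost contact structures are homotopic as soon as they induce the same orientation. For odd $n$ this holds by assumption. For even $n$ it can be arranged by reversing one coorientation. Cover the closure of $M\setminus Z$ by finitely many closed balls, and apply Proposition~\ref{cover} to $M\setminus Z$ with its Whitney metric. Extend the resulting map by the identity on $Z$, as above, and compose with $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (1) is the case $Z=\emptyset$. For even $n$, the group $\H^n$ has an orientation reversing isometry, so in (2) and (3) we may assume that the map preserves the orientation. On any given ball, an orientation preserving diffeomorphism of $\R^{2n+1}$ agrees with a compactly supported one. Theorem~\ref{main} now gives (2). It also gives the sufficiency in (3), since homeomorphisms of $\R^d$, $d\geq5$, are locally uniform limits of diffeomorphisms~\cite{KS}. The necessity is the degree obstruction of~\cite{BLP}.
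\end{proof}

We end with a question. Theorem~\ref{main} starts from a diffeomorphism, and we do not know whether the smooth structure plays any role. Are two closed contact manifolds of dimension at least five bi-Lipschitz equivalent whenever they are homeomorphic, by an orientation preserving map if $n$ is odd?

\end{document}
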